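\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\C{{\bf C}}
\def\R{{\bf R}}
\def\T{{\bf T}}
\def\Z{{\bf Z}}
\def\cO{{\mathcal O}}
\def\cL{{\mathcal L}}
\def\cU{{\mathcal U}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}

\title{Conjugacy of parabolic actions on Kirchberg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A faithful action of an infinite discrete group $G$ on a unital simple
C*-algebra is called parabolic if it is integrable on the hereditary kernel of
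an invariant pure state. For countable amenable $G$ and separable nuclear
algebras, two parabolic actions are shown to be conjugate, with no cocycle
perturbation, if and only if there is a unit preserving $KK^G$-equivalence
between them. Every value of the invariant is attained. Hence each outer action
on a unital Kirchberg algebra has a parabolic perturbation which is canonical
up to conjugacy. As an application, all quasi-free automorphisms of
$\cO_\infty$ with absolutely continuous spectrum are conjugate to the free
shift.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the paper \cite{BK} of Bratteli and Kishimoto. Building
on \cite{EK}, they show that certain trace scaling automorphisms $\alpha,\beta$
with the same action on $K_0$ satisfy
$\alpha=\Ad U\circ\sigma\beta\sigma^{-1}$ for an automorphism $\sigma$ and a
unitary $U$. In one situation they dispose of $U$. The dual of a circle action
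shifts a sequence of projections with sum $1$, and along such a sequence the
equation for a coboundary can be solved exactly. This gives a classification up
to conjugacy of certain circle actions on Kirchberg algebras, by equivariant
$K$-theory and the class of the unit \cite[Corollary 4.1]{BK}.

Classification up to cocycle conjugacy has since been carried very far. For
Kirchberg algebras it is due to Nakamura \cite{Nak} for single automorphisms and
to Gabe and Szab\'o \cite{GS} for general groups; for the unital stably finite
case see \cite{Gar}. The cocycle can be removed when the group is compact
\cite[Corollary 6.4]{GS}. For infinite discrete groups it cannot be removed in
general: the automorphisms of a Kirchberg algebra are not classifiable up to
conjugacy by countable structures \cite{KLP}.

On a unital algebra an infinite family of orthogonal projections cannot have
sum $1$, since some state vanishes on all of them. We show here that if only one
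state is missed by a freely permuted family, then $K$-theory again determines
the action up to conjugacy. We also show that such actions occur in every
cocycle conjugacy class of outer actions. The hypothesis can be stated without
projections. For a state $\varphi$ of $A$ let
$$
B_\varphi=\{a\in A\mid \varphi(a^*a)=\varphi(aa^*)=0\}
$$
be its hereditary kernel.

\begin{definition}\label{def}
A faithful action $\alpha$ of a countably infinite group $G$ on a unital
separable simple C*-algebra $A$ is {\em parabolic\/} if there are an invariant
pure state $\varphi$ and a strictly positive element $h\in B_\varphi$ such that
$\sum_{g\in G}\alpha_g(h^2)$ converges unconditionally in the strict topology of
$M(B_\varphi)$. An automorphism is parabolic if the action of $\Z$ which it
generates is.
\end{definition}

In other words the action on $B_\varphi$ is integrable, or proper, in the sense
of Rieffel \cite{Rie}. The name is taken from parabolic M\"obius
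transformations, which act properly off a single fixed point; see
Example~\ref{mobius}. The basic example is the {\em free shift\/} $\gamma$ on
$\cO_\infty=C^*(s_g\mid g\in G)$, given by $\gamma_k(s_g)=s_{kg}$.

For a unital $G$-algebra $A$ let $[\iota_A]\in KK^G(\C,A)$ be the class of the
unital inclusion. We call $x\in KK^G(A,A')$ {\em unital\/} if
$[\iota_A]\otimes x=[\iota_{A'}]$. Our main result is the following. The UCT is
not assumed.

\begin{theorem}\label{main}
Let $G$ be a countably infinite amenable group, and let $\alpha,\beta$ be
parabolic actions of $G$ on unital separable simple nuclear C*-algebras $A,A'$.
The following are equivalent:
\begin{enumerate}
\item There is an isomorphism $\theta:A\to A'$ with
$\theta\alpha_g=\beta_g\theta$ for all $g\in G$.
\item There is a unital $KK^G$-equivalence between $(A,\alpha)$ and
$(A',\beta)$.
\end{enumerate}
\end{theorem}

The proof is given in Section~3, after preparations in Section~2.

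\begin{remark}\label{rem}
In this situation $A$ is automatically a Kirchberg algebra, $\alpha_g$ is outer
for $g\ne1$, and $\varphi$ is the only invariant state (Lemma~\ref{basic}).
Non-zero powers of a parabolic automorphism are clearly parabolic. So are its
roots, because they preserve its unique invariant state.
\end{remark}

Parabolicity puts no restriction on the invariant, as we prove in Section~4.

\begin{theorem}\label{range}
Let $G$ be a countably infinite amenable group. Every action of $G$ on a
non-zero unital separable nuclear C*-algebra is unitally $KK^G$-equivalent to a
parabolic action on a unital Kirchberg algebra.
\end{theorem}

An $\alpha$-cocycle $u$ is an {\em asymptotic coboundary\/} if
$u_g=\lim_{t\to\infty}v_t\alpha_g(v_t^*)$ for a continuous path of unitaries
$v_t$.

\begin{corollary}\label{canon}
Every outer action of a countably infinite amenable group on a unital Kirchberg
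algebra can be perturbed to a parabolic action by an asymptotic coboundary. Any
two such perturbations are conjugate.
\end{corollary}

\begin{proof}
Existence follows from Theorem~\ref{range} and \cite[Theorem 6.2]{GS}, which is
quoted as (C) in Section~2. An asymptotic coboundary is homotopic to a
coboundary, so perturbing by it does not change the action up to unital
$KK^G$-equivalence. Uniqueness thus follows from Theorem~\ref{main}.
\end{proof}

For single automorphisms we get a statement of the same form as
\cite[Corollary 1.4]{BK}, but with no unitary.

\begin{corollary}\label{auto}
Let $A$ be a unital Kirchberg algebra with the UCT and $K_1(A)=0$. Then
$\alpha\mapsto\alpha_*$ is a bijection from the conjugacy classes of parabolic
automorphisms of $A$ onto the conjugacy classes of automorphisms of
$(K_0(A),[1])$. In particular $\cO_n$, $2\le n\le\infty$, has exactly one
parabolic automorphism up to conjugacy, and it is conjugate to all its non-zero
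powers and to all its roots.
\end{corollary}

\begin{proof}
Here $KK(A,A)={\rm End}\,K_0(A)$. So if $\alpha_*$ and $\beta_*$ are conjugate,
then $\alpha$ and $\beta$ are cocycle conjugate by \cite{Phi} and \cite{Nak}.
The resulting $KK^{\Z}$-equivalence is unital, by the Pimsner--Voiculescu exact
sequence $K_1(A)\to KK^{\Z}(\C,A)\to K_0(A)$. Now apply Theorem~\ref{main}. For
surjectivity, lift an automorphism of $(K_0(A),[1])$ to $A$ by \cite{Phi},
tensor it with the free shift, and use Corollary~\ref{canon}.
\end{proof}

For a separable infinite-dimensional Hilbert space $H$, realize $\cO_\infty$ as
the C*-algebra generated by a linear map $s$ on $H$ with
$s(\xi)^*s(\eta)=\langle\xi,\eta\rangle1$. A unitary representation $\pi$ on $H$
defines the quasi-free action $s(\xi)\mapsto s(\pi_g\xi)$. For faithful $\pi$
these actions are all conjugate if $G$ is finite \cite{GI}, and all cocycle
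conjugate if $G$ is amenable \cite{GS}.

\begin{corollary}\label{qf}
Let $G$ be countably infinite and amenable. The quasi-free action of $\pi$ is
conjugate to the free shift if and only if $\pi$ is faithful and contained in a
multiple of the regular representation. In particular, all quasi-free
automorphisms of $\cO_\infty$ given by unitaries with absolutely continuous
spectrum are conjugate, whatever the spectrum and its multiplicity.
\end{corollary}

\begin{proof}
The vacuum state is pure and invariant. Its hereditary kernel contains
$\mathfrak K(H)=\overline{\rm span}\,s(H)s(H)^*$ non-degenerately. If $\pi$ is
contained in a multiple of the regular representation, there is a total sequence
$\zeta_j\in H$ with $\sum_g s(\pi_g\zeta_j)s(\pi_g\zeta_j)^*\le1$. Then
$h^2=\sum_j2^{-j}s(\zeta_j)s(\zeta_j)^*$ is as in Definition~\ref{def}. The
inclusion $\C\subset\cO_\infty$ is a $KK^G$-equivalence for every quasi-free
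action \cite{Pim}, so Theorem~\ref{main} applies. Conversely, a conjugacy with
the free shift matches the vacuum states, by Remark~\ref{rem}. It therefore
makes $\bigoplus_{n\ge1}\pi^{\otimes n}$ equivalent to a multiple of the regular
representation.
\end{proof}

\begin{remark}
The closest predecessor of Theorem~\ref{range} is the work of Matsumoto and
Sogabe \cite{MS}. They use Pimsner algebras to construct ergodic actions on all
unital Kirchberg algebras, and ergodic cocycle perturbations of outer actions of
infinite amenable groups. We know of no earlier conjugacy classification of the
kind given in Theorem~\ref{main}. Its proof takes \cite{GS} as input. The plan of
improving an almost equivariant map by small changes comes from Ornstein's
isomorphism theorem \cite{Orn} and from \cite{EK}. A version of Ornstein's
theorem for the hyperfinite II$_1$ factor has recently been proved by Nicoara
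and Popa \cite{NP}. We do not treat flows, non-amenable groups, or the conjugacy
problem for the trace scaling automorphisms of \cite{BK} themselves.
\end{remark}

\section{Wandering projections}

From now on $G$ is countably infinite and amenable, and $A,A'$ are unital,
separable, simple and nuclear. A unital cocycle embedding
$(\theta,u):(A,\alpha)\to(A',\beta)$ consists of a unital embedding $\theta$ and
a $\beta$-cocycle $u$ with $\theta\alpha_g=\Ad u_g\circ\beta_g\theta$. It is a
cocycle conjugacy if $\theta$ is onto. We shall use the following known results.
In (A)--(D) the algebras are Kirchberg algebras and the actions are outer.

\begin{itemize}
\item[(A)] There is a central sequence of isometries $t_n\in A$ with
$\alpha_g(t_n)^*t_n\to0$ for $g\ne1$ \cite[Theorem 3.15]{GS}. Moreover $\alpha$
is cocycle conjugate to $\alpha\otimes\id_{\cO_\infty}$ \cite[Theorem 3.4]{Sz}.
\item[(B)] If two unital cocycle embeddings $(\theta,u)$, $(\theta',u')$ have
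the same $KK^G$-class, there is a continuous path of unitaries $v_t\in A'$,
$t\ge0$, with $\Ad v_t\circ\theta\to\theta'$ pointwise and
$v_tu_g\beta_g(v_t^*)\to u'_g$ for all $g$ \cite[Theorem 5.8]{GS}.
\item[(C)] Every unital $KK^G$-equivalence is the class of a cocycle conjugacy
whose cocycle is an asymptotic coboundary \cite[Theorem 6.2]{GS}.
\item[(D)] Every unital completely positive (u.c.p.) map $A\to A$ is a pointwise
norm limit of maps $a\mapsto c^*ac$, with $c\in A$ an isometry
\cite[Proposition 1.7]{KP}.
\item[(E)] Let a unital separable nuclear $G$-algebra $D$ be represented
unitally, faithfully and covariantly on a separable Hilbert space $H$, with
$D\cap\mathfrak K(H)=0$. Then the Toeplitz algebra $\mathcal T$ of the Hilbert
bimodule $H\otimes D$ is a Kirchberg algebra \cite{Kum}, and
$D\subset\mathcal T$ is a $KK^G$-equivalence (\cite{Pim}, see also \cite{M2}).
\end{itemize}

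For a pure state $\varphi$ put $B=B_\varphi$ and
$$
E=\{x\in A\mid\varphi(xx^*)=0\}.
$$
This closed right ideal is a Hilbert $A$-module with $\mathfrak K(E)=B$, and
$E=\overline{hA}$ for every strictly positive $h\in B$. By Kadison's
transitivity theorem,
\begin{equation}\label{kad}
A=\C1+E+E^*.
\end{equation}
Thus $\varphi$ is the only state which vanishes at $h^2$.

\begin{lemma}\label{basic}
If $\alpha$ is parabolic, then $\varphi$ is the only invariant state, $A$ is
purely infinite, and $\alpha$ is outer.
\end{lemma}

\begin{proof}
The finite partial sums of $\sum\alpha_g(h^2)$ are bounded, by the uniform
boundedness principle. So every invariant state vanishes at $h^2$. Since $\alpha$
is faithful, $A\neq\C$ and we may take $\|h\|=1$. The same bound then shows that
$A$ is infinite-dimensional. As $g\to\infty$ we have $\alpha_g(h)h\to0$, and
hence by \eqref{kad}
\begin{equation}\label{mix}
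\alpha_g(x)^*y\to0\quad(x,y\in E),\qquad
\alpha_g(h)(a-\varphi(a))\alpha_g(h)\to0\quad(a\in A).
\end{equation}

Let $b=(h^2-\frac12)_+$. For $0\ne a\ge0$ choose $y$ with $\varphi(y^*ay)=1$. By
\eqref{mix}, $\alpha_g(b)\precsim a$ in the sense of Cuntz for all but finitely
many $g$. By simplicity $1\precsim b\otimes1_n$ for some $n$. Apply the
preceding observation to $n$ orthogonal non-zero positive elements of
$\overline{aAa}$. For a suitable $g$ this gives
$1\precsim\alpha_g(b)\otimes1_n\precsim a$. So $A$ is purely infinite.

Suppose $\alpha_g=\Ad z$. As $\varphi$ is pure and invariant, we may assume
$z-1\in B$. By \eqref{mix}, $\alpha_{k^{-1}gk}(b)\to b$ as $k\to\infty$, for all
$b\in B$. Taking $b=h$ and using \eqref{mix} again, we see that the elements
$k^{-1}gk$ lie in a finite set. One of them occurs for infinitely many $k$, and
so acts trivially on $B$. Hence $g$ acts trivially on $B$, and $z-1$ is central
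in the simple non-unital algebra $B$. Thus $z=1$ and $g=1$.
\end{proof}

In the rest of this section, Hilbert $A$-modules carry actions compatible with
$\alpha$, and an {\em operator\/} is an equivariant adjointable map. The module
$\ell^2(G,A)$ has basis $(\delta_g)$ and action
$k(\delta_ga)=\delta_{kg}\alpha_k(a)$. Let $\cL$ be the direct sum of countably
many copies of it.

\begin{lemma}\label{summand}
If $\alpha$ is parabolic, $\ell^2(G,A)$ is isomorphic to a direct summand of $E$.
\end{lemma}

\begin{proof}
Call $x\in E$ square-integrable if $\delta_1\mapsto x$ extends to an operator
$\Lambda_x:\ell^2(G,A)\to E$. The element $h$ is square-integrable, with
$\Lambda_h^*x=(\alpha_g(h)x)_g$. If $x$ is square-integrable, so is $xy$ for
$y\in A$, since $\Lambda_{xy}=\Lambda_xM_y$ with
$M_y(\delta_ga)=\delta_g\alpha_g(y)a$. If $x\ne0$ we can choose $y$ so that $xy$
is an isometry.

Let $x$ be a square-integrable isometry, and let $q_1,q_2,\dots$ be orthogonal
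non-zero projections in $A$. The positive operators $\Lambda_xM_{q_i}\Lambda_x^*$
have norm at least $1$ and bounded partial sums. So the C*-algebra of operators
on $E$ is infinite-dimensional, and it contains orthogonal non-zero positive
elements $m_1,m_2,\dots$. Each $m_nh$ is non-zero and square-integrable. We thus
obtain square-integrable isometries $x_n$ such that the $\Lambda_{x_n}$ have
mutually orthogonal ranges.

Fix $n$. For an isometry $y\in A$ put $T=\Lambda_{x_ny}^*\Lambda_{x_ny}$. Then
$$
T\delta_1=(\alpha_g(y)^*c_gy)_g,\qquad c_g=\alpha_g(x_n)^*x_n,
$$
where $(c_g)\in\ell^2(G,A)$ and $c_1=1$. The tails of this vector are small
uniformly in $y$. Hence by (A) we can make $\|(T-1)\delta_1\|$ as small as we
wish. Let $f(t)=\min(1,t^{-1/2})$, and define the contractions
$$
R=\Lambda_{x_ny}f(T),\qquad C=(1-R^*R)^{1/2}=(1-T)_+^{1/2}.
$$
Both $\|C\delta_1\|^2$ and $\|(1-f(T))\delta_1\|$ are at most
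$\|(T-1)\delta_1\|$. By equivariance, $C$ and $1-f(T)$ can thus be made small in
norm on the vectors supported in any given finite set.

Choose finite sets $K_n$ such that $\Lambda_{x_n}^*h$ is within $2^{-n}$ of its
restriction to $K_n$. Then choose $y_1,y_2,\dots$ successively, with
corresponding $T_n,R_n,C_n$, and put $D_n=C_n\cdots C_1$, $D_0=1$. We require
that $\|D_n\delta_1\|<2^{-n}$, and that
$$
\|C_n\zeta\|<2^{-n},\qquad\|(1-f(T_n))\zeta\|<2^{-n}
$$
whenever $\zeta$ is supported in $K_n\cup K_{n+1}$ and
$\|\zeta\|\le\|\Lambda_{x_n}^*h\|+\|\Lambda_{x_{n+1}}^*h\|$. Now
$R_n^*h=f(T_n)M_{y_n}^*\Lambda_{x_n}^*h$, and $M_{y_n}^*$ is a contraction which
preserves supports. Hence $\|D_{n-1}^*R_n^*h\|\le2^{2-n}$ for $n\ge2$. Moreover
the $R_n$ have orthogonal ranges, and
$$
(R_nD_{n-1})^*(R_nD_{n-1})=D_{n-1}^*D_{n-1}-D_n^*D_n .
$$
So the partial sums of $\sum_nR_nD_{n-1}$ are contractions which converge
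strongly to an isometry. Their adjoints converge on $h$, and hence on $E$. The
limit is therefore an isometric operator.
\end{proof}

\begin{lemma}\label{swindle}
Let $\alpha$ be any action for which there is an isometry $t\in A$ with
$\alpha_g(t)^*t=0$ for $g\ne1$. Then $\ell^2(G,A)\cong\cL$. Moreover $X\cong\cL$
for every module $X$ which has $\ell^2(G,A)$ as a direct summand and admits an
operator $\Lambda:\ell^2(G,A)\to X$ with dense range.
\end{lemma}

\begin{proof}
It suffices to prove the second statement. Take disjoint sets $F_n\subset G$ with
$|F_n|=2^n$, and put $\eta_n=2^{-n/2}\sum_{k\in F_n}\delta_kt$. The vectors
$g\eta_n$, for $g\in G$ and $n\ge1$, are orthonormal. The series
$$
\sum_{g,n}\langle\delta_1,g\eta_n\rangle\langle g\eta_n,\delta_1\rangle
=\sum_n2^{-n}\sum_{g\in F_n^{-1}}\alpha_g(tt^*)
$$
converges in norm. So these vectors span a direct summand of $\ell^2(G,A)$
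isomorphic to $\cL$, and consequently $X\cong X\oplus\cL$. On the other hand
$X\oplus\cL\cong\cL$ by the equivariant stabilization theorem \cite{MP,M1}.
Indeed the operator
$(\zeta_n)\mapsto(\sum2^{-n}\Lambda\zeta_n,(4^{-n}\zeta_n))$ from $\cL$ to
$X\oplus\cL$ and its adjoint have dense ranges, so its polar part is an
equivariant unitary.
\end{proof}

\begin{proposition}\label{normal}
If $\alpha$ is parabolic, there is an isometry $s\in A$ such that the projections
$p_g=\alpha_g(ss^*)$ are mutually orthogonal and their finite sums form an
approximate unit of $B$.
\end{proposition}

\begin{proof}
The image of $\delta_1$ in Lemma~\ref{summand} is an isometry $t$ as in
Lemma~\ref{swindle}, and $\Lambda_h$ has dense range. So $E\cong\ell^2(G,A)$. Let
$s$ correspond to $\delta_1$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\alpha$ be parabolic, fix $s$ as in Proposition~\ref{normal}, and put
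$p=ss^*$. We regard $A$ as acting on the GNS space $H$ of $\varphi$, with cyclic
vector $\Omega$. Let $e$ be the projection onto $\C\Omega$, and let $H'$ be
another separable infinite-dimensional Hilbert space. For finite $S\subset G$ put
$$
P_S=\sum_{g\in S}p_g,\qquad N_S=1-P_S\ge e .
$$
For finite $K\subset G$ and $\delta>0$, let $\cU(K,\delta)$ be the set of
unitaries $w\in A$ which commute with $p$ and satisfy $\|\alpha_k(w)-w\|<\delta$
for $k\in K$.

The main step is Proposition~\ref{key}. It replaces a unitary which is invariant
up to a {\em fixed\/} error by one which is invariant up to an {\em arbitrarily
small\/} error, while hardly changing its action on a given finite set $F$. For
this we must control all translates of $F$ at once. We cut $G$ into tiles and show
that the translates in different tiles are close to being exactly free. In the
first lemma it is essential that $K_0$ does not depend on $S$.

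\begin{lemma}\label{ext}
For every finite $F\subset A$ and $\eps>0$ there is a finite set $K_0\ni1$ with
the following property. If $S\subset G$ is finite, every unitary $Z$ on
$N_{SK_0}H\otimes H'$ extends to a unitary $U$ on $H\otimes H'$ which commutes
with $p_g\otimes1$ for $g\in SK_0$ and satisfies
$$
\|[U,\alpha_g(a)\otimes1]\|<\eps,\qquad g\in S,\ a\in F .
$$
\end{lemma}

\begin{proof}
We may assume $F=F^*$. We treat all $S$ together by working with bounded families
$z=(z_S)_S$ of operators on $H\otimes\ell^2$, with the supremum norm. Call a
family $(1\otimes m_S)_S$ a {\em scalar}. A {\em creator\/} is a family
$$
X(y,c)_S=\sum_{g\in SK}\alpha_g(y)\otimes c_{S,g},
$$
where $y\in pA$, the finite set $K$ is independent of $S$, and
$\|c\|^2=\sup_S\|\sum_gc_{S,g}^*c_{S,g}\|$ is finite. We often omit the index $S$.
Let $\mathcal A$ be the C*-algebra generated by the scalars and the creators, and
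let $\mathbb E=\varphi\otimes\id$, a map from $\mathcal A$ to the scalars.

{\em Step 1: normal ordering.} For coefficients $c,c'$ as above put
$$
\Delta(a)=\sum_g\alpha_g(a)\otimes c_g^*c'_g,\qquad a\in A .
$$
Then $\|\Delta(a)\|\le\|a\|\|c\|\|c'\|$. Since the $p_g$ are orthogonal,
$X(y,c)^*X(y',c')=\Delta(y^*y')$; in particular creators are bounded. For
$d_g=c_g^*c_g'$, both $\sum d_g^*d_g$ and $\sum d_gd_g^*$ are bounded by
$\|c\|^2\|c'\|^2$. Hence $\Delta(a)$ is a creator if $a\in p_kA$, the adjoint of a
creator if $a\in Ap_k$, and a scalar if $a=1$. By \eqref{kad} such $a$ span a
dense subspace of $A$. So every $\Delta(a)$ is in the closed span of the scalars,
the creators and their adjoints.

The product of a creator and a scalar, in either order, is a creator. By induction
on the length of a word it follows that $\mathcal A$ is the closed span of the
scalars and the products
\begin{equation}\label{wick}
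X_1\cdots X_nY_m^*\cdots Y_1^*,\qquad n+m\ge1,
\end{equation}
where the $X_i,Y_j$ are creators. Such a product is killed by $\mathbb E$. It is
also killed by compression with $(N_{SL})_S$ once the finite set $L$ is large.
Therefore
\begin{equation}\label{exc}
\lim_{L\uparrow G}\ \sup_S\|N_{SL}z_SN_{SL}-N_{SL}\mathbb E(z)_S\|=0,
\qquad z\in\mathcal A .
\end{equation}
Fix isometries $j_g$, $g\in G$, on $\ell^2$ with orthogonal ranges. Taking
$c_g=c_g'=j_g^*$ for $g\in S$ shows that $\mathcal A$ contains
$$
\tilde a=\Big(\sum_{g\in S}\alpha_g(a)\otimes j_gj_g^*\Big)_S,\qquad a\in A .
$$

{\em Step 2: a quasi-central element.} Write $e$ also for the constant family
$e\otimes1$. Since $eze=\mathbb E(z)e$, the closed span $\mathcal I$ of
$\mathcal Ae\mathcal A$ is an ideal in $\mathcal A+\mathcal I$. Given
$y_1,\dots,y_n\in pA$ and a finite set $K$, put $c_g=j_g^*$ for $g\in SK$ and
$$
R=X(y_1,c)\cdots X(y_n,c)=\sum_{\mu\in(SK)^n}x_\mu\otimes c_\mu .
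$$
Here $x_\mu=\alpha_{g_1}(y_1)\cdots\alpha_{g_n}(y_n)$ and
$c_\mu=c_{g_1}\cdots c_{g_n}$ for $\mu=(g_1,\dots,g_n)$, so that
$c_\mu c_\nu^*=\delta_{\mu\nu}1$. Every product $X(y_1,c^1)\cdots X(y_n,c^n)$
equals $Rm$ for such an $R$, with the bounded scalar
$m=\sum_\mu c_\mu^*c^1_{g_1}\cdots c^n_{g_n}$. By \eqref{wick}, $\mathcal Ae$ is
therefore in the closed span of the elements $em$ and $Rem$ with $m$ scalar.

Let $\mathcal B$ be the C*-algebra generated by all the $ReR^*$. Then
$e\mathcal B=0$, and if $(b_\lambda)$ is an approximate unit of $\mathcal B$, then
$(e+b_\lambda)$ is one of $\mathcal I$. Its convex hull contains a quasi-central
approximate unit \cite{Arv}. So there is a polynomial $b$ in the elements $ReR^*$,
without constant term, such that
\begin{equation}\label{qc}
\|[\tilde a,e+b]\|<\eps/4,\qquad a\in F .
\end{equation}
A monomial $R_1eR_1^*\cdots R_keR_k^*$ equals $R_1meR_k^*$, where
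$m=\mathbb E(R_1^*R_2)\cdots\mathbb E(R_{k-1}^*R_k)$. In this way we fix an
expression $e+b=\sum_iz_ie{z_i'}^*$, a finite sum with $z_i,z_i'\in\mathcal A$.

{\em Step 3: substitution.} Let $L$ be a finite set containing $1$ and all the sets
$K$ which occur in $b$. Let $\kappa$ be a self-adjoint operator on
$N_{SL}H\otimes H'$, extended by zero. On $H\otimes H'\otimes\ell^2$, replace $e$
by $\kappa$ in the expression just fixed. A monomial becomes
$$
\sum_{\mu,\nu}M_{\mu\nu}\,x_\mu\kappa\,{x'_\nu}^*\otimes1
$$
with complex coefficients $M_{\mu\nu}$. These vanish unless $\mu$ and $\nu$ have
the same first entry, because the $p_g$ are orthogonal. Hence
$$
\sum_iz_{i,S}\,\kappa\,{z'}_{i,S}^*=\tilde\kappa\otimes1,\qquad
\tilde\kappa=\kappa+\sum_{g\in SL}\kappa_g,\quad\kappa_g=p_g\kappa_gp_g .
$$

We claim that for any fixed $u_1,\dots,u_r,u'_1,\dots,u'_r\in\mathcal A$,
\begin{equation}\label{sub}
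\Big\|\sum_iu_{i,S}\,\kappa\,{u'}_{i,S}^*\Big\|\le
\|\kappa\|\Big(\Big\|\sum_iu_ie{u_i'}^*\Big\|+o(1)\Big)
\end{equation}
as $L\uparrow G$, uniformly in $S$ and $\kappa$. Let $Q,Q'$ be the rows
$(u_{i,S}N_{SL})_i$ and $(u'_{i,S}N_{SL})_i$. The left side equals
$\|\,|Q|(\kappa\otimes1_r)|Q'|\,\|$. Let $\Gamma=[\mathbb E(u_i^*u_j)]$ and
$\Gamma'=[\mathbb E({u'_i}^*u'_j)]$. By \eqref{exc}, $|Q|-N_{SL}\Gamma_S^{1/2}$ and
$|Q'|-N_{SL}{\Gamma'_S}^{1/2}$ tend to zero uniformly in $S$. Scalars commute with
$\kappa$, so the left side of \eqref{sub} is at most
$\|\kappa\|(\|\Gamma^{1/2}{\Gamma'}^{1/2}\|+o(1))$. The same computation, with $e$
in place of both $N_{SL}$ and $\kappa$, gives
$\|\sum u_ie{u_i'}^*\|=\|\Gamma^{1/2}{\Gamma'}^{1/2}\|$. This proves \eqref{sub}.

Apply \eqref{sub} to
$[\tilde a,e+b]=\sum_i\big((\tilde az_i)e{z_i'}^*-z_ie(\tilde a^*z_i')^*\big)$. By
\eqref{qc} we can choose $K_0=L$ so large that
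$\|[\alpha_g(a)\otimes1,\tilde\kappa]\|\le\eps\|\kappa\|/4$ for all $S$, all
$\kappa$, all $g\in S$ and all $a\in F$. Given $Z$, write $Z=\exp(i\kappa)$ with
$\|\kappa\|\le\pi$, and put $U=\exp(i\,{\rm Re}\,\tilde\kappa)$.
\end{proof}

The next lemma is a form of the well-known fact that free products with respect to
pure states behave like Toeplitz algebras; cf.\ \cite{Oz}.

\begin{lemma}\label{free}
Let $\sigma_1,\dots,\sigma_r$ be normal unital representations of $B(H)$ on one
Hilbert space. Suppose that the projections $Q_i=\sigma_i(1-e)$ are mutually
orthogonal and that $\sum Q_i\ne1$. If $\sigma_1',\dots,\sigma_r'$ is another such
family, then $\sigma_i(x)\mapsto\sigma_i'(x)$ extends to an isomorphism of the
C*-algebras generated by the two families.
\end{lemma}

\begin{proof}
Let $H_0=(1-e)H$. Let $\mathcal F=\bigoplus_{d\ge0}\mathcal F_d$ be the free
product of $r$ copies of $(H,\Omega)$, with its standard representations
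$\lambda_i$ of $B(H)$. Thus $\mathcal F_d$ is the sum of copies of
$H_0^{\otimes d}$ over all $(i_1,\dots,i_d)$ with adjacent entries distinct. It
suffices to compare $(\sigma_i)$ with $(\lambda_i)$.

The representation $\sigma_i$ identifies the range of $Q_i$ with
$H_0\otimes\ker Q_i$. Iterating this, we see that the non-zero space
$\bigcap_i\ker Q_i$ generates a reducing subspace on which $(\sigma_i)$ is a
multiple of $(\lambda_i)$. On its complement $\mathcal H$ we have $\sum Q_i=1$.
There, for each $d\ge1$, the iteration gives an isometry
$$
V_d:\mathcal H\cong\bigoplus_{(i_1,\dots,i_d)}H_0^{\otimes d}\otimes
(1-Q_{i_d})\mathcal H\subset\mathcal F_d\otimes\mathcal H .
$$
We have $(\lambda_i(x)\otimes1)V_d=V_{d'}\sigma_i(x)$, where $d'=d$ if $x$ commutes
with $e$, $d'=d+1$ if $x=(1-e)xe$, and $d'=d-1$ if $x=ex(1-e)$ and $d\ge2$. So the
isometry $V=n^{-1/2}\sum_{d=1}^nV_d$ satisfies
$\|(\lambda_i(x)\otimes1)V-V\sigma_i(x)\|\le4n^{-1/2}\|x\|$. Letting $n\to\infty$,
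the norm on $\mathcal H$ of any polynomial in the $\sigma_i(x)$ is at most the norm
of the corresponding polynomial in the $\lambda_i(x)$.
\end{proof}

\begin{lemma}\label{couple}
For every finite set $F$ of unitaries of $A$ and $\eps>0$ there are a finite
$K\subset G$ and $\delta>0$ with the following property. For all
$w,w'\in\cU(K,\delta)$ and all finite $L\subset G$ there is a u.c.p.\ map
$\rho:A\to B(H)$ such that
$$
\rho(p_g)=p_g,\qquad\|\rho(\alpha_g(waw^*))-\alpha_g(w'a{w'}^*)\|\le10\eps,
\qquad g\in L,\ a\in F.
$$
\end{lemma}

\begin{proof}
Take $K_0$ from Lemma~\ref{ext}. Choose a finite $K_1\supset K_0$ with
$|K_0|<\eps|K_1|$, and a finite $\Phi\subset G$ with
$|k\Phi\,\triangle\,\Phi|<\eps|\Phi|/|K_1|$ for $k\in K_1$. Put $K=\Phi\Phi^{-1}$.

We use a standard random tiling. Label the elements of $G$ by independent uniform
variables in $[0,1]$, and let $c(g)$ be the element of $g\Phi$ with the least
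label. The {\em tiles\/} are the non-empty level sets of $c$. Each tile $T$ has
$|T|\le|\Phi|$ and $T^{-1}T\subset K$. Let $g_T$ be the element of $T$ with the
greatest label, and put
$$
S_T=\{g\mid gK_0\subset T\setminus\{g_T\}\} .
$$
The probability that $c(gk)\ne c(g)$ is at most
$|k\Phi\,\triangle\,\Phi|/|\Phi|$. The probability that the greatest label on
$gK_1$ occurs in $gK_0$ is $|K_0|/|K_1|$. Hence any given $g$ lies in
$\bigcup_TS_T$ with probability at least $1-2\eps$.

Fix a tile $T$ and write $S=S_T$. The set $T\setminus SK_0$ is not empty. So we can
write the infinite rank projection $N_{SK_0}-e$ as a sum of non-zero projections
$r_g\in B(H)$, $g\in T\setminus SK_0$. Put $r_g=p_g$ for $g\in SK_0$. Choose a
unitary $Z$ on $N_{SK_0}H\otimes H'$ with
$$
Z(e\otimes1)Z^*=N_T\otimes1,\qquad
Z(r_g\otimes1)Z^*=p_g\otimes1\quad(g\in T\setminus SK_0).
$$
Extend it to $U_T$ by Lemma~\ref{ext}.

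Let $w\in\cU(K,\delta)$. The unitaries $\alpha_g(w)$, $g\in T$, are within $\delta$
of each other, and $\alpha_g(w)$ commutes with $p_g$. So if $\delta$ is small
enough, depending only on $|\Phi|$ and $\eps$, there is a unitary $w_T$ which
commutes with $p_g$ and is within $\eps$ of $\alpha_g(w)$ for all $g\in T$. Define
$$
\sigma_T(x)=\Ad\big((w_T\otimes1)U_T\big)(x\otimes1),\qquad x\in B(H).
$$
Then $\sigma_T(1-e)=P_T\otimes1$ and $\sigma_T(r_g)=p_g\otimes1$ for $g\in T$, and
$$
\|\sigma_T(\alpha_g(a))-\alpha_g(waw^*)\otimes1\|<3\eps,\qquad g\in S_T,\ a\in F.
$$
Define $\sigma'_T$ in the same way from $w'$, with the same $U_T$.

Lemma~\ref{free} applies to these two families, with $T$ running over the tiles
which meet $L$. By Arveson's theorem the resulting isomorphism extends to a
u.c.p.\ map $\rho_0$ on $B(H\otimes H')$. For a vector state $\omega$ of $B(H')$,
the map $x\mapsto(\id\otimes\omega)\rho_0(x\otimes1)$ fixes $p_g$ for every
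$g\in L$. It sends $\alpha_g(waw^*)$ to within $6\eps$ of $\alpha_g(w'a{w'}^*)$ if
$g\in L\cap\bigcup S_T$, and to within $2$ in any case. There are only finitely
many possibilities for the pairs $(T,g_T)$ with $T\cap L\neq\emptyset$. Choose one
such map for each configuration, and let $\rho$ be the expectation.
\end{proof}

Let $\mathcal C=C_b([0,\infty),A)/C_0([0,\infty),A)\supset A$, with the induced
action. Let $\mathcal N$ be the C*-algebra of invariant elements of $\mathcal C$
which commute with $p$. The algebra $\cO_\infty$ has an asymptotically central
continuous path of unital endomorphisms, because its first factor embedding into
$\cO_\infty\otimes\cO_\infty$ is asymptotically unitarily equivalent to an
isomorphism \cite{Phi}. So by (A) there is a unital copy of $\cO_\infty$ in
$\mathcal N$ which commutes with $A$. We fix one.

\begin{lemma}\label{dom}
For every finite set $F$ of unitaries and $\eta>0$ there are $K$ and $\delta$ such
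that for all $w,w'\in\cU(K,\delta)$ there is an isometry $z\in\mathcal N$ with
$$
\|waw^*z-zw'a{w'}^*\|\le\eta,\qquad a\in F .
$$
\end{lemma}

\begin{proof}
Use Lemma~\ref{couple} with $10\eps<\eta^2/2$. Write $x=waw^*$ and
$x'=w'a{w'}^*$. Let $(\Phi_n)$ be a left F\o lner sequence, and take $\rho$ for
$L=\Phi_n^{-1}$. By nuclearity and Arveson's theorem there are u.c.p.\ maps
$B(H)\to A$ which converge to the identity pointwise on $A$. Compose $\rho$ with
one of them and apply (D). We get an isometry $c_n\in A$ such that, for
$g\in\Phi_n^{-1}$ and $a\in F$,
$$
\|c_n^*\alpha_g(x)c_n-\alpha_g(x')\|<\eta^2/2,\qquad
\|c_n^*p_gc_n-p_g\|<1/(3n^2).
$$
Since $x,x'$ are unitaries and $p$ is a projection, this implies
$$
\|x\alpha_g(c_n)-\alpha_g(c_n)x'\|<\eta,\qquad\|[p,\alpha_g(c_n)]\|<1/n,
\qquad g\in\Phi_n .
$$
We now average as in \cite{GS}. Put
$$
z_n=|\Phi_n|^{-1/2}\sum_{g\in\Phi_n}\alpha_g(t_nc_n),
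$$
where $t_n$ is taken so far out in the sequence of (A) that the errors due to it
tend to zero. Then $z_n^*z_n\to1$, $[p,z_n]\to0$, $\alpha_k(z_n)-z_n\to0$ for all
$k$, and $\limsup\|xz_n-z_nx'\|\le\eta$.

Finally let $o_0(\tau),o_1(\tau)$ represent two isometries with orthogonal ranges in
our copy of $\cO_\infty$, and read their indices modulo $2$. Define
$$
z(\tau)=(n+1-\tau)^{1/2}o_n(\tau)z_n+(\tau-n)^{1/2}o_{n+1}(\tau)z_{n+1},
\qquad n\le\tau\le n+1 .
$$
This path represents the required isometry.
\end{proof}

To pass from isometries to unitaries we adapt the homotopy argument of Phillips
\cite{Phi}.

\begin{proposition}\label{key}
For every finite $F\subset A$ and $\eps>0$ there are $K$ and $\delta$ with the
following property. If $w$ is connected to $1$ by a continuous path in
$\cU(K,\delta)$, there is a continuous path of unitaries $y_\tau\in A$,
$\tau\ge0$, commuting with $p$, such that
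$$
\lim_{\tau\to\infty}\|\alpha_g(y_\tau)-y_\tau\|=0\quad(g\in G),\qquad
\|y_\tau ay_\tau^*-waw^*\|<\eps\quad(a\in F,\ \tau\ge0).
$$
\end{proposition}

\begin{proof}
We may assume that $F=F^*$ consists of unitaries. Take $K,\delta$ from
Lemma~\ref{dom} with $\eta=\eps/12$. Choose $w_0=1,w_1,\dots,w_m=w$ on the path so
that $\psi_j=\Ad w_j$ satisfies $\|\psi_j(a)-\psi_{j-1}(a)\|\le\eta$ on $F$. In our
copy of $\cO_\infty$ choose a partition of $1$ into projections $e_0,\dots,e_m$ of
$K_0$-class $1$ and $f_1,\dots,f_m$ of class $-1$. Define homomorphisms
$A\to\mathcal C$ by
\begin{align*}
\Theta(a)&=\psi_0(a)e_0+\sum_{j=1}^m\psi_j(a)(e_j+f_j),\\
\Theta'(a)&=\psi_m(a)e_m+\sum_{j=0}^{m-1}\psi_j(a)(e_j+f_{j+1}).
\end{align*}
Their difference is $\sum_j(\psi_j(a)-\psi_{j-1}(a))f_j$, which has norm at most
$\eta$ on $F$.

The projections $q_j=e_j+f_j$ have class $0$, so each $q_j\cO_\infty q_j$ contains
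$\cO_2$ unitally. Adding up the generators, we get $r_1,r_2\in\cO_\infty$ which
commute with $\Theta(A)$ and satisfy
$r_i^*r_i=r_1r_1^*+r_2r_2^*=1-e_0$. Lemma~\ref{dom} gives isometries
$z_j\in\mathcal N$ with $\|\psi_0(a)z_j-z_j\psi_j(a)\|\le\eta$ on $F$. Choose
isometries $o_j\in\cO_\infty$ with $o_jo_j^*=e_j$, and put
$z=\sum_{j=1}^mo_jz_jq_j$. Then $z^*z=1-e_0$, and
$$
\psi_0(a)z-z\Theta(a)=\sum_{j=1}^mo_j\big(\psi_0(a)z_j-z_j\psi_j(a)\big)q_j .
$$
The summands have orthogonal supports and orthogonal ranges. So the norm is at most
$\eta$ on $F$, however large $m$ is. Let
$$
Y=o_0(1-zz^*+zr_1^*z^*)+r_2^*z^*\in\mathcal N .
$$
The two terms are partial isometries, with supports $1-zr_2r_2^*z^*$ and
$zr_2r_2^*z^*$ and with ranges $e_0$ and $1-e_0$. So $Y$ is unitary. Since
$o_0\psi_0(a)=\Theta(a)o_0$, we have $\|Y\psi_0(a)-\Theta(a)Y\|\le5\eta$ on $F$.

In the same way there is a unitary $Y'\in\mathcal N$ with
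$\|Y'\psi_m(a)-\Theta'(a)Y'\|\le5\eta$ on $F$. Then $y={Y'}^*Y$ satisfies
$\|yay^*-waw^*\|\le11\eta$ on $F$. Represent $y$ by a path $y(\tau)$. The unitary
part of $py(\tau)p+(1-p)y(\tau)(1-p)$, for sufficiently large $\tau$, gives the
required path.
\end{proof}

Let $(A',\beta)$ be a second parabolic system, with $s'$ and $p'=s'{s'}^*$ as in
Proposition~\ref{normal}. A {\em matching\/} from $A$ to $A'$ is a family of
cocycle conjugacies of the form
$$
\theta_t=\Ad v_t\circ\theta,\qquad u^t_g=v_tu_g\beta_g(v_t^*),\qquad t\ge0,
$$
such that $\theta_t(p)=p'$ for all $t$ and $u_g^t\to1$ for all $g$. Here
$(\theta,u)$ is a cocycle conjugacy and $v_t$ is a continuous path of unitaries.
The matching is {\em $(K,\delta)$-small\/} if $\|u^t_k-1\|<\delta$ for all $k\in K$
and $t\ge0$. The inverses $(\theta_t^{-1},\theta_t^{-1}(u^t)^*)$ form a matching
from $A'$ to $A$, which is just as small.

\begin{lemma}\label{improve}
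For every finite $F\subset A$ and $\eps>0$ there are $K$ and $\delta$ with the
following property. Given a $(K,\delta)$-small matching $(\theta_t)$, any finite
$K'$ and any $\delta'>0$, there is a $(K',\delta')$-small matching $(\theta'_t)$
with $\|\theta_0'(a)-\theta_0(a)\|<\eps$ for $a\in F$.
\end{lemma}

\begin{proof}
Let $(K,2\delta)$ be given by Proposition~\ref{key}. We may assume $v_0=1$. The
unitaries $w_t=\theta^{-1}(v_t^*)$ commute with $p$, and
$$
\theta_t\circ\Ad w_t=\theta_0,\qquad\|\alpha_g(w_t)-w_t\|=\|u_g^t-u_g\| .
$$
So $(w_t)$ is a path in $\cU(K,2\delta)$ starting at $1$. Choose $r$ with
$\|u_k^t-1\|<\delta'/2$ for $k\in K'$ and $t\ge r$. Let $(y_\tau)$ be the path
which Proposition~\ref{key} gives for $w_r$. After discarding an initial segment we
have $\|\alpha_k(y_\tau)-y_\tau\|<\delta'/2$ for $k\in K'$ and all $\tau$. The path
$v'_\tau=v_{r+\tau}\theta(y_\tau)$ defines the isomorphisms
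$\theta'_\tau=\theta_{r+\tau}\circ\Ad y_\tau$, with cocycles
$\theta_{r+\tau}(y_\tau\alpha_g(y_\tau^*))u_g^{r+\tau}$. This matching has the
required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (1)$\Rightarrow$(2) is clear. Assume (2). By Lemma~\ref{basic} and
(C) there is a cocycle conjugacy $(\theta,u)$ whose class is unital. The isometries
$s,s'$ define equivariant unital embeddings $j,j'$ of $(\cO_\infty,\gamma)$ into
$A,A'$. By (E) the inclusion $\C\subset\cO_\infty$ is a $KK^G$-equivalence, so
$(\theta j,u)$ and $(j',1)$ have the same class. By (B) there is a path $v_t$ with
$v_t\theta(p)v_t^*\to p'$ and $v_tu_g\beta_g(v_t^*)\to1$. Correcting $v_t$ for
large $t$ by unitaries which tend to $1$, we obtain a matching. Its tails are as
small as we please.

Let $(a_i)$ and $(a_i')$ be dense sequences in $A$ and $A'$. We construct matchings
with initial isomorphisms $\phi_n:A\to A'$, and finite sets $F_n$, which lie in $A$
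for odd $n$ and in $A'$ for even $n$. The $n$th matching, or its inverse if $n$ is
even, will be small enough for Lemma~\ref{improve} to apply with $(F_n,2^{-n})$.
Start with $F_0=\emptyset$, $F_1=\{a_1\}$ and a sufficiently small matching. For
odd $n$ put
$$
F_{n+1}=F_{n-1}\cup\phi_n(F_n)\cup\{a_1',\dots,a_n'\}.
$$
This set is known before the next matching is chosen. So Lemma~\ref{improve} gives
a next matching which is small enough for $(F_{n+1},2^{-n-1})$ and has $\phi_{n+1}$
within $2^{-n}$ of $\phi_n$ on $F_n$. For even $n$ do the same with the inverses.
We may also arrange that the cocycles of the $\phi_n$ tend to $1$ pointwise on $G$.

Let $n$ be odd, $a\in F_n$ and $b=\phi_n(a)\in F_{n+1}$. Then
$$
\|\phi_{n+2}(a)-\phi_n(a)\|\le\|a-\phi_{n+1}^{-1}(b)\|
+\|\phi_{n+1}^{-1}(b)-\phi_{n+2}^{-1}(b)\|<2^{1-n}.
$$
Together with $\|\phi_{n+1}(a)-\phi_n(a)\|<2^{-n}$, this shows that $(\phi_n)$
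converges pointwise. By symmetry so does $(\phi_n^{-1})$, and the limit of
$(\phi_n)$ is an isomorphism. It is equivariant because the cocycles tend to $1$.
\end{proof}

\section{Parabolic actions in a given cocycle conjugacy class}

We first find a model with an invariant pure state. Then we make its action
parabolic by an equivariant version of the absorption argument of Voiculescu and
Kasparov; cf.\ \cite{Arv}.

\begin{lemma}\label{model}
Every non-zero unital separable nuclear $G$-algebra $D$ is unitally
$KK^G$-equivalent to a Kirchberg $G$-algebra $(A,\alpha)$ with an invariant pure
state whose module $E$ has $\ell^2(G,A)$ as an equivariant direct summand.
\end{lemma}

\begin{proof}
By amenability $D$ has an invariant state $\psi$. Apply (E) to a covariant
representation containing $H_\psi\otimes(\C\oplus\ell^2(G))$, where $D$ acts on the
first factor and $G$ acts diagonally. The creation operators of
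$\Omega_\psi\otimes1$ and $\Omega_\psi\otimes\delta_g$ are isometries $z$ and $t_g$
in $\mathcal T$ with orthogonal ranges. The isometry $z$ is invariant, $G$ permutes
the $t_g$, and
$$
z^*dz=t_g^*dt_g=\psi(d)1,\qquad d\in D .
$$

The algebra $\mathcal T$ is the closed span of $D$ and the monomials
$T_\mu T_\nu^*$ in the creation operators. For $m$ of either kind, $z^{*n}mz^n$ is
a scalar multiple of a power of $z$ or $z^*$ when $n$ is large. So there is at most
one state $\omega$ on $\mathcal T$ with $\omega(z)=1$. There is one, since $z$ is a
proper isometry. By uniqueness it is pure and invariant.

Replacing $(D,\psi)$ by $(\mathcal T,\omega)$ and repeating the construction, we may
thus assume that $\psi$ is pure. Put $A=\mathcal T$, and let $\varphi$ be the
composition of $\psi$ with the vacuum expectation onto $D$. Let $J$ be the closed
right ideal generated by $B_\psi$ and the creation operators. By \eqref{kad} for
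$D$, the invariant state $\varphi$ is the only state which vanishes on $J$. So it
is pure, and $J=E$. We have $t_g^*B_\psi=0$ and
$t_g^*T_{\xi\otimes d}=\langle\Omega_\psi\otimes\delta_g,\xi\rangle d$. Hence
$(t_g^*x)_g\in\ell^2(G,A)$ for a dense set of $x\in E$. So the equivariant isometry
$\delta_g\mapsto t_g$ of $\ell^2(G,A)$ into $E$ is adjointable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{range}]
Let $(A,\alpha,\varphi)$ be as in Lemma~\ref{model}. By Lemma~\ref{swindle},
$E\cong E\oplus\cL$. For an adjointable map $V$ between Hilbert $G$-modules write
$g(V)=gVg^{-1}$. Call $V$ {\em almost equivariant\/} if every $g(V)-V$ is compact.
An almost equivariant unitary between countably generated modules defines a class
in $KK^G(\C,A)$.

Let $Y=E^\infty$ be the countable direct sum of copies of $E$. Forgetting the
action, $Y^\infty\cong\ell^2(A)$ by Kasparov's stabilization theorem, since $A$ is
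a summand of $E$. Any unitary $u$ between Hilbert modules with $G$-actions gives an
equivariant unitary $\delta_g\otimes y\mapsto\delta_g\otimes g(u)y$ between their
tensor products with $\ell^2(G)$. So we may identify $\ell^2(G)\otimes Y^\infty$
with $\cL$.

From an approximately invariant approximate unit \cite[Lemma 1.4]{Kas} we get
positive $d_n\in\mathfrak K(Y)$ with $\sum d_n^2=1$ strictly and
$\sum_n\|g(d_n)-d_n\|<\infty$ for each $g$. By amenability there are unit vectors
$\xi_n\in\ell^2(G)$ with $\sum_n\|g\xi_n-\xi_n\|<\infty$ for each $g$. Then
$Vy=(\xi_n\otimes d_ny)_n$ is an almost equivariant adjointable isometry
$Y\to\cL$. Let $\Sigma:E\oplus Y\to Y$ be the shift, an equivariant unitary. The
formula
$$
U(x,\zeta)=V\Sigma(x,V^*\zeta)+(1-VV^*)\zeta
$$
defines an almost equivariant unitary $U:E\oplus\cL\to\cL$.

The class of $U$ is zero. To see this, replace $V$ in the formula by the isometries
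$(\cos t\,V,\sin t\,1_Y):Y\to\cL\oplus Y$, $0\le t\le\pi/2$. This gives a norm
continuous path of almost equivariant unitaries from $U\oplus1_Y$ to an equivariant
unitary. Since $E\cong E\oplus\cL$ and $\cL\cong\ell^2(G,A)$, we obtain an almost
equivariant unitary $W:E\to\ell^2(G,A)$ whose class is zero.

Put $v_g=W^*g(W)\in1+\mathfrak K(E)=1+B$. This is an $\alpha$-cocycle in $A$, and
$\beta_g=\Ad v_g\circ\alpha_g$ preserves $\varphi$. Let $x=W^*\delta_1\in E$. Then
$v_g\alpha_g(x)=W^*\delta_g$. So the projections $\beta_g(xx^*)$ are mutually
orthogonal, and their finite sums form an approximate unit of $B$. Hence $\beta$ is
faithful, and it is parabolic with $h=\sum_gc_g\beta_g(xx^*)$ for any summable
family $c_g>0$.

It remains to compare the units. Let $A^v$ and $E^v$ be the Hilbert
$(A,\alpha)$-modules $A$ and $E$ with the action $a\mapsto v_g\alpha_g(a)$. Then
$A^v$ is an equivariant Morita equivalence between $(A,\beta)$ and $(A,\alpha)$. It
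takes the unit class of $\beta$ to $[A^v]$. As $A$ is unital, $[A^v]-[A]$ is the
class of the identity map $A^v\to A$. The elements $v_g-1\in B$ act compactly on the
module $\{f\in C([0,1],A)\mid f(1)\in E\}$. This module therefore gives a homotopy
to the identity map $E^v\to E$. Since $W:E^v\to\ell^2(G,A)$ is equivariant, the
class of the latter map is that of $W^*$, which is zero. So the equivalence is
unital.
\end{proof}

We finish with a geometric example, and with an example which shows that
integrability cannot be weakened to mixing.

\begin{example}\label{mobius}
Let $\Gamma\subset PSL_2(\R)$ be a torsion-free lattice. Let $g\in\Gamma$ be a
parabolic element which generates the stabilizer of a point $\xi$ of the boundary
circle $S^1$. Suppose that $\chi:\Gamma\to\Z$ is a homomorphism with $\chi(g)\ne0$,
as happens for the congruence subgroup $\Gamma(2)$. The group $N=\ker\chi$ acts
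minimally, topologically freely and amenably on $S^1$. So $A=C(S^1)\rtimes N$ is
simple and nuclear, and $g$ induces an automorphism $\alpha$ of $A$.

The stabilizer of $\xi$ in $N$ is trivial. Hence evaluation at $\xi$ extends
uniquely to a state $\varphi$ of $A$, which is pure and invariant. Identify
$S^1\setminus\{\xi\}$ with $\R$ so that $g$ is a translation. The function
$h(x)=\exp(-|x|)$ shows that $\alpha$ is parabolic. Thus $\alpha$ is determined up to
conjugacy, among parabolic automorphisms, by its unital $KK^{\Z}$-equivalence class.
\end{example}

\begin{example}
Let $\mu$ be a singular probability measure on $\T$ whose Fourier coefficients tend
to zero. Let $\alpha$ be the quasi-free automorphism of $\cO_\infty$ given by
multiplication by $z$ on $L^2(\mu)$. The vacuum $\varphi$ is an invariant pure
state, and $\|b\,\alpha^n(b')\|\to0$ as $|n|\to\infty$ for all
$b,b'\in B_\varphi$. By (E), $\alpha$ is unitally $KK^{\Z}$-equivalent to the free
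shift. By Corollary~\ref{qf} it is not conjugate to it.
\end{example}

\end{document}
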